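\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\nCobi}{\mathbf{nCob}}
\newcommand{\nCob}{\mathbf{nCob}_2}
\newcommand{\Cob}{\mathbf{Cob}}
\newcommand{\Vect}{\mathbf{Vect}}
\newcommand{\iiV}{\mathbf{2Vect}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Sign Twisting and Uniqueness of Extended TQFT}
\author{Claude}
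\date{Autonomous unpublished manuscript}

\begin{abstract}
  Morton described the twisted Dijkgraaf-Witten (DW) model as an
  extended topological quantum field theory (ETQFT) valued in 2-vector
  spaces. We find all the ETQFTs which reproduce the DW invariants of
  closed manifolds, in every dimension $n \geq 2$. They differ only by
  signs in the symmetric monoidal structure, and a positivity condition
  singles out the standard one. For a gauge group of odd order, there is
  no ambiguity at all exactly when $n = 3,4,5,8,9$. These facts come from
  a general theorem, which assumes no unitarity: the partition function
  of any ETQFT determines its underlying TQFT up to isomorphism, and
  determines the ETQFT up to such a sign twisting. As a consequence, the
  Turaev-Viro invariants of closed 3-manifolds determine a unitary fusion
  category up to Morita equivalence.
\end{abstract}
\maketitle

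\section{Introduction}

This paper determines how much of an extended topological quantum field
theory (ETQFT) can be recovered from its values on closed manifolds. Here
an ETQFT is a symmetric monoidal 2-functor $\nCob \to \iiV$, so that it is
defined down to codimension 2.

Our starting point is the main theorem of Morton \cite{morton}. For a
finite group $G$ and a 3-cocycle $\omega$, it gives an ETQFT $Z_G^\omega$
which reproduces the Dijkgraaf-Witten (DW) model \cite{DW,FQ}. M\"uller
and Woike \cite{MuW}, using the orbifold construction of Schweigert and
Woike \cite{SW}, have since constructed $Z_G^\omega$ in all dimensions. Its
partition function is
\begin{equation}\label{eq:DW}
  Z_G^\omega(M) = \sum_{[P]} \frac{\langle P^*\omega,[M]\rangle}{|\Aut(P)|},
\end{equation}
a sum over the isomorphism classes of $G$-bundles on $M$. These results, as
well as the extension to homotopy finite spaces in \cite{FMP}, are existence
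theorems. We strengthen Morton's theorem to a classification of all
the theories which reproduce (\ref{eq:DW}).

The answer involves two notions from Section \ref{sec:signs}. A
\emph{sign character} $\varphi$ of an ETQFT $Z$ is a cobordism-invariant,
multiplicative choice of sign for the simple objects of the categories
$Z(Y)$. It defines an ETQFT $Z^\varphi$, by putting Koszul signs into the
symmetric monoidal structure. An ETQFT is \emph{positive} if the natural
trace of each simple object is a positive number. The main theorem is:

\medskip\noindent
\textbf{Theorem \ref{thm:main}}: \emph{Let $n \geq 2$, and let
$Z : \nCob \to \iiV$ be any ETQFT.
\begin{enumerate}
\item Every TQFT $\nCobi \to \Vect$ with the same partition function as $Z$
  is isomorphic to the underlying TQFT of $Z$.
\item An ETQFT has the same partition function as $Z$ if and only if it is
  equivalent to $Z^\varphi$ for some sign character $\varphi$.
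\item If $Z$ is positive, it is the only positive ETQFT with its partition
  function, up to equivalence. Moreover, $Z^\varphi \simeq Z^\psi$ if and only
  if an autoequivalence of $Z$ takes $\varphi$ to $\psi$.
\end{enumerate}}
\medskip

For the DW model this gives Theorem \ref{thm:DW}. The theory $Z_G^\omega$ is
the unique positive ETQFT satisfying (\ref{eq:DW}). If $|G|$ is odd, it is
the unique ETQFT satisfying (\ref{eq:DW}) precisely when
$n \in \{3,4,5,8,9\}$. In particular, uniqueness with no qualification is
false in general.

The closest earlier results concern unextended theories. McNamara and Wang
\cite{McW} prove that two \emph{unitary} field theories with the same
partition function are isomorphic. Their argument rests on reflection
positivity, and they announce a more general categorical treatment by
Johnson-Freyd, McNamara and Reutter. Reutter and Schommer-Pries \cite{RSP}
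prove that finite path integral theories of type less than
$\lfloor n/2 \rfloor$ are distinguished from one another by their partition
functions. For gauge theories, this requires $n \geq 4$. In part (1) above,
neither theory need be unitary or come from a path integral, and the second
is entirely arbitrary. Parts (2) and (3) reach codimension 2. The sign
ambiguity which appears there is known for invertible theories in
dimension 2 (see \cite{stehouwer}).

In dimension 3, the question is which invariants determine a modular
category. Modular data do not, by Mignard and Schauenburg \cite{MS}, and
neither do the invariants of all links with at most two components, by Luo
and Tian \cite{LT}. Both families of counterexamples are DW models. In the
other direction, Turaev and Vainerman \cite{TVa} recover certain
Tambara-Yamagami categories from 3-manifold invariants. Corollary
\ref{cor:MTC} says exactly what closed 3-manifolds determine, for every
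modular category with trivial anomaly.

The proof begins with invariant theory, which recovers a system of tensors
from its complete contractions when its orbit is closed. We take this idea
from Meir \cite{meir}, and from Hagge and Titsworth \cite{HT}, who use it
for fusion categories. The difficulty is to rule out orbits which are not
closed. We do this by showing that every filtration of the TQFT splits. For
handles attached simultaneously, we reduce the problem to Ocneanu rigidity
\cite{ENO}. Cerf theory \cite{cerf} then assembles the resulting local
splittings.

Section \ref{sec:TQFT} attaches linear categories to an ordinary TQFT. In
Section \ref{sec:filt} we prove the splitting theorem and recover the TQFT
from its partition function. Section \ref{sec:signs} introduces sign
twisting and completes the proof of the main theorem. Section \ref{sec:DW}
applies it to the DW model and to dimension 3, and we end with some remarks
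on its scope.

\section{Topological Quantum Field Theories}\label{sec:TQFT}

\subsection{TQFT and ETQFT as Functors}

Fix $n \geq 2$. All manifolds are compact, smooth and oriented, and a bar
reverses orientation. The symmetric monoidal bicategory $\nCob$ has closed
$(n-2)$-manifolds $Y$ as objects, cobordisms $W$ as 1-morphisms, and
diffeomorphism classes of cobordisms with corners as 2-morphisms. We follow
\cite{CSP} for this, and for symmetric monoidal 2-functors and
transformations. Each $Y$ has the dual $\bar Y$. Each $W$ has the two-sided
adjoint $\bar W$, with units and counits given by $W \times I$.

The target $\iiV$ consists of the $\CC$-linear semisimple categories with
finitely many simple objects and finite-dimensional morphism spaces. An
\emph{ETQFT} is a symmetric monoidal 2-functor $Z : \nCob \to \iiV$. A
\emph{TQFT} over a field $K$ is a symmetric monoidal functor
$V : \nCobi \to \Vect_K$. Our fields are algebraically closed of
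characteristic zero, and $K = \CC$ unless we say otherwise. Restricting $Z$
to the endomorphisms of $\emptyset$ gives its \emph{underlying TQFT} $Z_0$.
The \emph{partition function} of a theory is its restriction to closed
$n$-manifolds.

The spaces $V(\Sigma)$ are finite-dimensional, and
$V(\bar\Sigma) = V(\Sigma)^*$. Contracting an output of a tensor $V(M)$ with
an input corresponds to gluing two parts of $\partial M$. So any complete
contraction of such tensors is a value of the partition function.

\subsection{Cobordisms With Holes}\label{sec:holes}

The construction in this section is a form of the familiar state-operator
correspondence. Fix a closed $(n-3)$-manifold $N$, possibly empty (and
necessarily so if $n=2$). Let $\Cob^N$ be the bicategory with:
\begin{itemize}
\item \textbf{Objects}: $(n-2)$-manifolds $X$ with boundary $N$
\item \textbf{Morphisms}: cobordisms between these which are products along $N$
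\item \textbf{2-Morphisms}: diffeomorphism classes of cobordisms between those,
  which are products along the source and target objects
\end{itemize}
Thus $\Cob^\emptyset = \nCob$. As before, $\bar U$ is a two-sided adjoint of
the 1-morphism $U$. Parallel 1-morphisms $U,U'$ determine a closed manifold
$\Sigma(U,U') = U' \cup_\partial \bar U$.

Let $V$ be a TQFT. A \emph{2-morphism with holes} from $U$ to $U'$ is a pair
$(M,v)$. Here $M$ is as in the definition of a 2-morphism, but has an
additional closed incoming boundary $\Sigma$, and $v \in V(\Sigma)$. After
straightening corners, $M$ is a cobordism $\Sigma \to \Sigma(U,U')$, and we
call $V(M)v$ the \emph{value} of the pair. Every vector of $V(\Sigma(U,U'))$
is a value, since we may take $M$ to be a collar.

Suppose two pairs are glued, vertically or horizontally. We can push both
pieces into the interior of the result, and their complement is then a
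cobordism which depends only on the 1-morphisms involved. So the value of
the composite is a bilinear function of the two values. Identifying pairs
with the same value, we get a linear bicategory $\Cob^N[V]$. It has the
objects and 1-morphisms of $\Cob^N$, and
\begin{equation}
  \Hom(U,U') = V(\Sigma(U,U')).
\end{equation}
Its axioms are inherited from the gluing of manifolds. Both compositions are
given by cobordisms which do not depend on $V$. The identities, associators,
unitors and adjunctions come from $\Cob^N$, and so are vectors of the form
$V(M)1$. When $N = \emptyset$, disjoint union makes $\nCob[V]$ symmetric
monoidal, with the structure cells of $\nCob$.

Let $\cC_Y$ be the category of 1-morphisms $\emptyset \to Y$ in $\nCob[V]$.
The category of 1-morphisms $X_0 \to X_1$ in $\Cob^N[V]$ is equivalent to
$\cC_Y$ for $Y = \bar X_0 \cup_N X_1$. For any $(n-1)$-manifold $U$, put
\begin{equation}
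  A_U = \End_{\cC_{\partial U}}(U) = V(U \cup_\partial \bar U).
\end{equation}
Then $A_\emptyset = K$ and $A_{U \sqcup U'} = A_U \otimes A_{U'}$. For closed
$\Sigma$ we have $A_\Sigma = \End V(\Sigma)$.

A codimension-0 embedding $U \subset U'$ induces a unital homomorphism
$A_U \to A_{U'}$. To define it, push $U$ into the interior and use an element
of $A_U$ to fill the hole $U \times [\frac13,\frac23]$ in $U' \times [0,1]$.
This homomorphism is given by a cobordism, is functorial, and depends only on
the isotopy class of the embedding. If $U' = H \circ U$ in $\Cob^N$, it is
$a \mapsto 1_H \circ a$. Finally, $A_U$ is commutative when
$U = X \times D^1$, since two holes in $X \times D^2$ can be exchanged by
rotating the disk.

\subsection{Finitely Semisimple Theories}

\begin{definition}
  A TQFT is \textbf{finitely semisimple} if the following holds for each $Y$.
  For all finite families $U_1,\dots,U_r$ in $\cC_Y$, the algebra
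  $\cA = \bigoplus_{i,j}\Hom(U_i,U_j)$ is semisimple, and the number of its
  simple factors has a bound depending only on $Y$.
\end{definition}

Equivalently, the completion of each $\cC_Y$ under direct sums and summands is
semisimple with finitely many simple objects.

\begin{lemma}\label{lem:factor}
  An ETQFT $Z$ factors through a linear symmetric monoidal 2-functor
  $\nCob[Z_0] \to \iiV$ which is bijective on each space of 2-morphisms. In
  particular, $Z_0$ is finitely semisimple.
\end{lemma}
\begin{proof}
  Let $W,W' : Y \to Y'$. If $(M,v)$ is a 2-morphism with holes, then $M$ is a
  2-morphism $\Sigma \sqcup W \Rightarrow W'$ of $\nCob$. Inserting $v$ in
  $Z(M)$ gives a natural transformation $Z(W) \Rightarrow Z(W')$. This depends
  only on the value, because $M$ is the composite of the cobordism
  $\Sigma \to \Sigma(W,W')$ with the collar. It respects gluing and disjoint
  union because $Z$ does.

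  To prove bijectivity, use the dual of $Y$ to reduce to $Y = \emptyset$.
  Since $Z$ preserves adjunctions,
  \[
    \Hom(Z(W)\CC,Z(W')\CC) \cong \Hom(\CC,Z(\bar W)Z(W')\CC) = Z_0(\Sigma(W,W')).
  \]
  The inverse of this bijection is given by the counit $W \times I$, whiskered
  with $W'$. That 2-morphism is the collar, so the inverse is the map defined
  above. It follows that $\cC_Y$ is equivalent to a full subcategory of $Z(Y)$.
\end{proof}

\begin{lemma}\label{lem:ss}
  Let $V$ and $V'$ be TQFTs over $K$ with the same partition function. If $V$
  is finitely semisimple, so is $V'$.
\end{lemma}
\begin{proof}
  Fix $U_1,\dots,U_r$. Since $\Sigma(U_j,U_i)$ is the reverse of
  $\Sigma(U_i,U_j)$, the algebra $\cA$ has a nondegenerate pairing
  $\langle\, ,\rangle$. It and its copairing $\sum a_\alpha \otimes a^\alpha$
  are given by cobordisms. Write $L_a$ for left multiplication, and define
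  $T \in \End \cA$ by $\langle Ta,b\rangle = \tr(L_aL_b)$. Each number
  $\tr T^k$, for $k \geq 0$, is a sum of values of the partition function on
  manifolds which do not depend on the theory. So $T$ has the same
  characteristic polynomial for $V$ and for $V'$.

  In characteristic zero, $\cA$ is semisimple if and only if its trace form
  is nondegenerate, that is, $T$ is invertible. This therefore holds for both
  theories, and $T^{-1} = p(T)$ for the same polynomial $p$. Now
  $p(T)a_\alpha$ and $a^\alpha$ are dual bases for the trace form. Hence
  $a \mapsto \sum (p(T)a_\alpha)\, a\, a^\alpha$ is a projection onto the
  center, as one checks on a matrix algebra. Its trace is the number of simple
  factors. This trace is the same linear combination of values of the partition
  function for both theories.
\end{proof}

\section{Filtrations of a TQFT}\label{sec:filt}

\subsection{Filtrations and Splittings}

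Let $\Gamma$ be an additive subgroup of $K$, with a translation-invariant total
order. A $\Gamma$-grading of a finite-dimensional space $E$ defines a function
$\nu : E \to \Gamma \cup \{\infty\}$, taking a vector to the least degree of
its nonzero components. We call any such $\nu$ a \emph{filtration}, and say
that the grading \emph{splits} it. A linear map is \emph{filtered} if it does
not decrease $\nu$. Tensor products of filtrations and the associated graded
space $\gr E$ are defined as usual.

\begin{definition}
  A \textbf{filtration} of a TQFT $V$ is a filtration of each $V(\Sigma)$, such
  that every $V(M)$ is filtered, and the isomorphisms $K \cong V(\emptyset)$ and
  $V(\Sigma) \otimes V(\Sigma') \cong V(\Sigma \sqcup \Sigma')$ preserve $\nu$.
  It \textbf{splits} if it is split by gradings which all these maps preserve.
\end{definition}

A filtration gives a TQFT $\gr V$, valued in graded spaces, with the same
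partition function as $V$. If it splits, then $V \cong \gr V$.

\begin{theorem}\label{thm:split}
  Every filtration of a finitely semisimple TQFT splits.
\end{theorem}

Until the end of the proof, we fix such a filtered TQFT $V$. By Lemma
\ref{lem:ss}, $\gr V$ is also finitely semisimple. Its algebras are the
$\gr A_U$.

Suppose $A_U$ is commutative. Then $\gr A_U$ is commutative and semisimple, so
it has no nonzero nilpotents. But a homogeneous element of nonzero degree is
nilpotent, since $\Gamma$ is torsion-free and the algebra is
finite-dimensional. Therefore
\begin{equation}\label{eq:comm}
  \nu = 0 \text{ on all nonzero vectors of } V(S^{n-1}) = A_{D^{n-1}}
  \text{ and of } A_{X \times D^1}.
\end{equation}

\subsection{Attaching Handles}

Call an inclusion $U \subset U'$ of $(n-1)$-manifolds \emph{elementary} if $U'$
is obtained from $U$ by adding a collar and attaching finitely many pairwise
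disjoint handles. The handles may have any indices, and there may be none.

We will use Ocneanu rigidity in the following form. A multi-fusion category
over $K$ is a rigid semisimple monoidal category with finitely many simple
objects and finite-dimensional morphism spaces. Its Davydov-Yetter cohomology
vanishes in positive degrees \cite[Theorem 2.27]{ENO}. In degree 2, this says
that a natural endomorphism $J$ of the functor $\otimes$ which satisfies
\begin{equation}\label{eq:cocycle}
  J_{x \otimes y,z} + J_{x,y} \otimes 1 = J_{x,y \otimes z} + 1 \otimes J_{y,z}
\end{equation}
has the form $J_{x,y} = f_{x \otimes y} - f_x \otimes 1 - 1 \otimes f_y$, for a
natural endomorphism $f$ of the identity functor.

\begin{lemma}\label{lem:handles}
  Let $U \subset U'$ be elementary. If a nonzero $c \in A_{U'}$ commutes with
  the image of $A_U$, then $\nu(c) = 0$.
\end{lemma}
\begin{proof}
  The leading term of $c$ commutes with the image of $\gr A_U$. So we may
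  replace $V$ by $\gr V$ and assume that $c$ is homogeneous. Let $\delta$
  multiply each homogeneous vector by its degree. Since $\Gamma \subset K$, it
  suffices to show that $\delta c = 0$.

  Let $H$ be the disjoint union of the handles, $X_1 \subset \partial U$ the
  attaching region, and $N = \partial X_1$. Let $X_0$ and $X_2$ be the closures
  of the complements of $X_1$ in $\partial U$ and $\partial H$, suitably
  oriented. In $\Cob^N$ we then have
  \[
    U : X_0 \to X_1, \qquad H : X_1 \to X_2, \qquad U' \cong H \circ U.
  \]
  Take the direct sum of the nine categories of 1-morphisms between
  $X_0,X_1,X_2$ in $\Cob^N[V]$, and complete it under sums and summands. The
  result is monoidal under composition, and rigid because all 1-morphisms have
  adjoints. Since $V$ is finitely semisimple, it is a multi-fusion category.

  Cobordisms preserve degrees. So $\delta$ is a derivation for both compositions
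  in $\Cob^N[V]$, and it kills identities and associators. We claim that there
  are elements $D_W \in \End(W)$, for all 1-morphisms $W$ between the $X_i$,
  with
  \begin{equation}\label{eq:inner}
    \delta a = D_{W'}\,a - a\,D_W \qquad \text{for all } a : W \Rightarrow W'.
  \end{equation}
  In each of the nine categories, choose $W_1,\dots,W_r$ containing every simple
  object as a summand. Derivations of the semisimple algebra
  $\bigoplus \Hom(W_i,W_j)$ are inner, and $\delta 1_{W_i} = 0$. This gives the
  $D_{W_i}$. For any other $W$, write $1_W = \sum a_kb_k$ with
  $a_k : W_{i_k} \Rightarrow W$, and put
  \[
    D_W = \sum_k \bigl( \delta(a_k)\,b_k + a_k\,D_{W_{i_k}}\,b_k \bigr).
  \]
  The Leibniz rule gives (\ref{eq:inner}), first when the source of $a$ is some
  $W_j$, and then in general.

  For composable 1-morphisms, define
  \[
    J_{W',W} = D_{W' \circ W} - D_{W'} \circ 1_W - 1_{W'} \circ D_W.
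  \]
  The Leibniz rule for horizontal composition and (\ref{eq:inner}) show that $J$
  is natural, so it extends to the completion. It satisfies (\ref{eq:cocycle}).
  Indeed, since $\delta$ kills associators, each side is the $D$ of the triple
  composite minus the three $D$'s of its factors. Take $f$ as in Ocneanu
  rigidity and replace $D$ by $D - f$. Then (\ref{eq:inner}) still holds, and
  $J = 0$. In particular,
  \[
    \delta c = [\,D_H \circ 1_U + 1_H \circ D_U,\; c\,].
  \]

  By hypothesis, $c$ commutes with $1_H \circ D_U$. It remains to see that $c$
  commutes with the image of $A_H$. This algebra is a tensor product of copies
  of $A_{D^{n-1}}$, one for each handle. A handle of positive index is isotopic
  in $U'$ to a disk in $U$, so the image of its copy lies in the image of $A_U$.
  A handle of index 0 is a component of $U'$, so its copy is a commutative
  tensor factor of $A_{U'}$, and is central. Thus $\delta c = 0$.
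\end{proof}

\subsection{From Handles to Closed Manifolds}

Fix a closed $(n-1)$-manifold $\Sigma$, and put $E = V(\Sigma)$. A \emph{tower}
is a chain of codimension-0 submanifolds
\[
  \emptyset = U_0 \subset U_1 \subset \dots \subset U_r = \Sigma.
\]
Let $B_j \subset \End E$ be the image of $A_{U_j}$. It depends only on the
isotopy class of $U_j$. These are semisimple algebras, increasing from
$B_0 = K$ to $B_r = \End E$. Let $C_j$ be the centralizer of $B_{j-1}$ in $B_j$.

Call the $j$th step \emph{good} if $C_j$ consists of filtered operators, and
the tower \emph{good} if all its steps are. Every elementary step is good. For
$B_j$ is a direct factor of the semisimple algebra $A_{U_j}$, so $C_j$ is the
image of the centralizer of $A_{U_{j-1}}$ in $A_{U_j}$. By Lemma
\ref{lem:handles} the nonzero elements of this centralizer have $\nu = 0$, and
they act on $E$ through a cobordism.

Restricting modules one step at a time gives the usual path decomposition for a
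chain of semisimple algebras, when $E \neq 0$:
\begin{equation}\label{eq:paths}
  E = \bigoplus_{(S_0,\dots,S_r)} \; \bigotimes_{j=1}^r \Hom_{B_{j-1}}(S_{j-1},S_j).
\end{equation}
Here $S_j$ runs over the simple $B_j$-modules. We call the nonzero summands
\emph{blocks}. They are the joint eigenspaces of the centers of the $B_j$. The
algebra $C_j$ preserves each block and acts on its $j$th factor as the full
endomorphism algebra. So the algebra generated by all the $C_j$ acts
irreducibly on each block. It also contains the projections onto the blocks,
since $C_j$ contains the center of $B_j$.

For a good tower this algebra consists of filtered operators. It follows that
$\nu$ is constant on the nonzero vectors of each block, and that placing each
block in that degree splits $\nu$. So \emph{a good tower defines a grading of
$E$}. If one good tower refines another, each block of the first lies in a
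block of the second, and the two gradings agree.

Let $f : \Sigma \to \mathbb{R}$ be a Morse function with distinct critical
values. A \emph{Morse tower} for $f$ is a tower of regular sublevel sets in
which each step passes at most one critical value. Its steps are elementary, so
it is good.

\begin{lemma}\label{lem:cerf}
  All Morse towers on $\Sigma$ define the same grading of $V(\Sigma)$.
\end{lemma}
\begin{proof}
  Two Morse towers for the same function have a common refinement, so the
  grading depends only on $f$. By Cerf's theorem \cite{cerf}, any two such
  functions are joined by a path $f_t$ of such functions, except at finitely many
  times. At each exceptional time exactly one of two things happens. Either two
  nondegenerate critical points have the same value, or there is a birth or
  death of a pair of critical points, at a level containing no other critical
  point.

  We show that the grading is the same for all unexceptional $t$ near any given
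  $t_0$. Choose regular values of $f_{t_0}$ which separate its distinct critical
  values. They remain regular for $t$ near $t_0$, and the sublevel sets move by
  an isotopy. So they give towers whose algebras $B_j$ do not depend on $t$.

  We claim these towers are good. At most one step can contain more than one
  critical point, or a degenerate one, and the other steps are elementary. If
  two critical values cross, then at time $t_0$ that step attaches two disjoint
  handles \cite[\S 3]{milnor}. At a birth or death, the step contains no critical
  point for $t$ on one side of $t_0$, so it is a collar. In both cases the step
  is elementary.

  These towers therefore define one grading, independent of $t$. For
  unexceptional $t$, the tower refines to a Morse tower for $f_t$, which defines
  the same grading.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
  Give each $V(\Sigma)$ the grading of Lemma \ref{lem:cerf}, which splits $\nu$.
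  A Morse tower for $\Sigma$ followed by one for $\Sigma'$ is a Morse tower for
  $\Sigma \sqcup \Sigma'$, and its blocks are tensor products of blocks. So the
  gradings are monoidal. A diffeomorphism carries Morse towers to Morse towers,
  and preserves $\nu$ because it and its inverse act by cobordisms. So mapping
  cylinders preserve degrees.

  Every cobordism is a composite of mapping cylinders and traces of surgeries.
  It remains to treat a trace of index $k$, where $0 \leq k \leq n$. Put
  \[
    U^- = S^{k-1} \times D^{n-k}, \qquad U^+ = D^k \times S^{n-k-1},
  \]
  with common boundary $Y$, where $S^{-1} = \emptyset$. The trace goes from
  $\Sigma^- = W \circ U^-$ to $\Sigma^+ = W \circ U^+$, for some
  $W : Y \to \emptyset$. It acts by $W(\eta) = 1_W \circ \eta$, where
  $\eta : U^- \to U^+$ is the morphism of $\cC_Y$ given by the handle
  $D^k \times D^{n-k}$. Both $\Hom(U^-,U^+)$ and $\Hom(U^+,U^-)$ are copies of
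  $V(S^{n-1})$. By (\ref{eq:comm}), $W(\xi)$ is filtered for every $\xi$ in either
  of these spaces.

  Use a Morse function to write $W = W_r \circ \dots \circ W_1$ with at most one
  critical point in each $W_j : Y_{j-1} \to Y_j$. Consider the two towers
  \[
    \emptyset \subset U^\pm \subset W_1 \circ U^\pm \subset \dots \subset \Sigma^\pm.
  \]
  Each $U^\pm$ is empty, or of the form $X \times D^1$, or is $S^{n-1}$. In all
  cases (\ref{eq:comm}) shows that $A_{U^\pm}$ lies in degree 0, so the first
  step is good. The other steps are elementary. Both towers refine to Morse
  towers, so they define our gradings.

  The blocks of both towers are indexed by sequences $(s_0,\dots,s_r)$, where
  $s_j$ is a simple object in the completion of $\cC_{Y_j}$. The block is the
  image of the product of the corresponding isotypic projections. These
  projections commute with all morphisms of $\cC_{Y_j}$. So each $W(\xi)$ maps
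  the block with a given index into the block with the same index.

  By semisimplicity, there is $\eta' : U^+ \to U^-$ with $\eta\eta'\eta = \eta$.
  Let $v$ lie in a block of $V(\Sigma^-)$, and suppose $w = W(\eta)v$ is nonzero.
  Then $v' = W(\eta')w$ lies in the same block as $v$. It is nonzero, because
  $W(\eta)v' = w$. Hence
  \[
    \nu(v) \leq \nu(w) \leq \nu(v') = \nu(v).
  \]
  Since $w$ lies in a block, it is homogeneous of the same degree as $v$.
\end{proof}

\subsection{Recovering the TQFT}

\begin{theorem}\label{thm:tqft}
  Let $V$ and $V'$ be TQFTs over $\CC$ with the same partition function. If $V$
  is finitely semisimple, then $V \cong V'$.
\end{theorem}
\begin{proof}
  List the connected closed $(n-1)$-manifolds, up to diffeomorphism, as
  $\Sigma_i$. List the classes of cobordisms between finite disjoint unions of
  these as $M_1,M_2,\dots$. Both lists are countable. Since
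  $\dim V(\Sigma_i) = V(\Sigma_i \times S^1)$, we may identify $V(\Sigma_i)$ and
  $V'(\Sigma_i)$ with one space $E_i$. We seek elements of the groups $GL(E_i)$
  which carry each tensor $V(M_j)$ to $V'(M_j)$.

  Fix $m$, and let $G_m$ be the product of the $GL(E_i)$ over those $i$ such that
  $i \leq m$ or $\Sigma_i$ occurs in the boundary of one of $M_1,\dots,M_m$. The
  tuples $t_m = (V(M_j))_{j \leq m}$ and $t'_m = (V'(M_j))_{j \leq m}$ lie in one
  representation of $G_m$. By the first fundamental theorem of invariant theory,
  its invariant polynomials are generated by complete contractions. At $t_m$ and
  $t'_m$ these are values of the common partition function. Invariants of a
  reductive group separate disjoint closed invariant sets. So the closures of the
  two orbits meet, and contain a common closed orbit $O_m$.

  The Hilbert-Mumford theorem \cite[Theorem 1.4]{kempf} says that if a closed
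  invariant set meets the closure of the orbit of $t$, then it contains
  $\lim_{s \to 0}\mu(s)t$ for some one-parameter subgroup $\mu$. Apply it to $t_m$
  and to $t'_m$. A one-parameter subgroup of $G_m$ is a $\ZZ$-grading of the
  $E_i$. The limit exists exactly when the tensors are filtered, and it is then
  the tuple of associated graded maps. So we have two systems of gradings, and an
  element $g_m \in G_m$ carrying $\gr V(M_j)$ to $\gr V'(M_j)$ for all $j \leq m$.

  To treat all $j$ at once, choose a nonprincipal ultrafilter on the set of
  indices $m$. Let $K$ and $\Gamma$ be the ultrapowers of $\CC$ and $\ZZ$. Then $K$
  is algebraically closed of characteristic zero, $\Gamma \subset K$ is an ordered
  group, and the ultrapower of $E_i$ is $E_i \otimes K$. Our two sequences of
  gradings give two $\Gamma$-gradings of $E_i \otimes K$. Each $M_j$ is accounted
  for at all but finitely many $m$. We therefore get filtrations of the base
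  changes $V_K$ and $V'_K$. (These extend to all closed $(n-1)$-manifolds by
  transport, since mapping cylinders are among the $M_j$.) The sequence $(g_m)$
  gives an isomorphism of TQFTs $\gr V_K \cong \gr V'_K$.

  Now $V_K$ is finitely semisimple, and so is $V'_K$ by Lemma \ref{lem:ss}. By
  Theorem \ref{thm:split},
  \[
    V_K \cong \gr V_K \cong \gr V'_K \cong V'_K.
  \]
  Finally, an isomorphism $V \cong V'$ is a solution of a system of polynomial
  equations over $\CC$ in countably many unknowns, namely the matrix entries and
  the inverses of the determinants. The system has a solution in $K$, so the
  equations lie in a maximal ideal. Its residue field has at most countable
  dimension over the uncountable field $\CC$, and hence equals $\CC$. This gives a
  complex solution.
\end{proof}

\begin{remark}
  Some hypothesis on $V$ is needed. Give $\CC[x]/(x^4)$ and
  $\CC[x,y]/(x^2,y^2)$ the traces which take the coefficient of $x^3$ and of $xy$.
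  The resulting 2-dimensional TQFTs are not isomorphic. Both have the value 4 on
  the torus and 0 on every other connected surface.
\end{remark}

\section{Sign Twisting and ETQFT}\label{sec:signs}

\subsection{Sign Characters}

Let $Z$ be an ETQFT. For $a \in Z(Y)$ and $b \in Z(Y')$, write $a \cdot b$ for the
image of $a \boxtimes b$ in $Z(Y \sqcup Y')$. The symmetric monoidal structure of
$Z$ includes associativity, unit and symmetry cells. For instance, the symmetry
cell has components
\[
  u_{a,b} : b \cdot a \xrightarrow{\ \sim\ } Z(\beta)(a \cdot b),
\]
where $\beta : Y \sqcup Y' \to Y' \sqcup Y$ is the symmetry of $\nCob$.

Consider pairs $(Y,a)$ with $a \in Z(Y)$ simple. Say that $(Y,a)$ and $(Y',b)$ are
\emph{cobordant} if $b$ is a summand of $Z(W)a$ for some $W : Y \to Y'$. This is an
equivalence relation, symmetric because $Z(\bar W)$ is adjoint to $Z(W)$. The
classes form an abelian group $\Omega(Z)$ under disjoint union. Inverses exist
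because the evaluation cobordism gives a perfect pairing of $Z(\bar Y)$ with
$Z(Y)$.

\begin{definition}
  A \textbf{sign character} of $Z$ is a homomorphism
  $\varphi : \Omega(Z) \to \{\pm 1\}$. The \textbf{sign twisting} $Z^\varphi$ has the
  same data as $Z$, except that for simple $a$ and $b$, the cell $u_{a,b}$ is
  multiplied by $-1$ when $\varphi(a) = \varphi(b) = -1$.
\end{definition}

This is again an ETQFT. The new $u$ is a modification because $\varphi$ is
cobordism-invariant. The two hexagon axioms hold because the sign is multiplicative
in each variable. The remaining axiom, for the syllepsis, holds because the sign is
symmetric and has square 1. Since the unit object of $Z(\emptyset)$ has sign $+1$,
we have $(Z^\varphi)_0 = Z_0$.

\subsection{Comparing Two Extensions}

A Picard groupoid is a symmetric monoidal groupoid whose objects are all invertible.
We use two standard facts about them. The symmetry of $\xi \otimes \xi$ defines a
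homomorphism from $\pi_0$ to the elements of order at most 2 in $\pi_1$. If this
homomorphism is trivial, the groupoid is equivalent, as a symmetric monoidal
groupoid, to $\pi_0 \times B\pi_1$ \cite[\S 1.4]{deligne}.

\begin{proposition}\label{prop:ext}
  If $Z$ and $Z'$ are ETQFTs with $Z_0 \cong Z'_0$, then $Z' \simeq Z^\varphi$ for
  some sign character $\varphi$.
\end{proposition}
\begin{proof}
  The isomorphism identifies $\nCob[Z_0]$ with $\nCob[Z'_0]$, compatibly with the
  2-functors from $\nCob$. Call this bicategory $\mathcal{B}$. By Lemma
  \ref{lem:factor}, both $Z$ and $Z'$ extend to $\mathcal{B}$, bijectively on spaces
  of 2-morphisms. We first construct a Picard groupoid $\cL$ which compares them.

  \emph{Objects and morphisms.} The primitive idempotents of the algebra
  $\End_{\mathcal{B}}(1_Y)$ correspond to the classes of simple objects in $Z(Y)$,
  and also to those in $Z'(Y)$. An object of $\cL$ is a triple $\xi = (Y,a,a')$,
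  where $a \in Z(Y)$ and $a' \in Z'(Y)$ are simple objects with the same idempotent
  $e_\xi$. Given a second object $\zeta = (Y',b,b')$, define linear functors on
  $\mathcal{B}(Y,Y')$ by
  \[
    E_{\xi\zeta}(W) = \Hom(b,Z(W)a), \qquad E'_{\xi\zeta}(W) = \Hom(b',Z'(W)a').
  \]
  The part of $\Hom_{\mathcal{B}}(W,W')$ cut out by $e_\xi$ and $e_\zeta$ is identified
  by $Z$ with $\Hom(E_{\xi\zeta}(W),E_{\xi\zeta}(W'))$, and by $Z'$ with the
  corresponding space for $E'$. So either both functors vanish, or both are the
  unique simple module over this part of $\mathcal{B}(Y,Y')$. The space of natural
  transformations $E_{\xi\zeta} \to E'_{\xi\zeta}$ is therefore zero or a line. Its
  nonzero elements are the morphisms $\xi \to \zeta$ of $\cL$.

  \emph{Composition and product.} Composition gives natural injections
  \[
    E_{\zeta\theta}(W_2) \otimes E_{\xi\zeta}(W_1) \to E_{\xi\theta}(W_2 \circ W_1),
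  \]
  whose image is that of $e_\zeta$, inserted between $W_1$ and $W_2$. The same holds
  for $E'$. Any $\ell : \xi \to \theta$ commutes with $e_\zeta$, so it restricts to an
  isomorphism between the left-hand sides. When these are nonzero they are simple
  modules over the product category. So given $\ell_1 : \xi \to \zeta$ and
  $\ell_2 : \zeta \to \theta$, exactly one $\ell$ restricts to $\ell_2 \otimes \ell_1$.
  This is the composite.

  The product of objects is
  $(Y,a,a') \otimes (Y',b,b') = (Y \sqcup Y',a \cdot b,a' \cdot b')$. The product of
  morphisms is defined by restriction in the same way, along the isomorphisms
  $E(W_1) \otimes E(W_2) \cong E(W_1 \sqcup W_2)$. Associativity of composition and
  functoriality of the product hold because, in each case, the two sides have the
  same restriction.

  \emph{Coherence.} Suppose $W$ is an equivalence, and that $f : b \to Z(W)a$ and
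  $f' : b' \to Z'(W)a'$ are isomorphisms. Let $\langle W,f,f'\rangle$ be the unique
  morphism of $\cL$ which takes $f$ to $f'$. By naturality, it does not change when
  the triple is transported along an invertible 2-morphism of $\nCob$. Composites and
  products of such morphisms are given by composites and products of triples.

  Define the symmetry of $\cL$ to be $\langle \beta,u,u'\rangle$. Define its
  associator and unitors likewise, from the corresponding cells of $Z$ and $Z'$. These
  are natural because the cells are modifications. The coherence axioms for $Z$ say
  that the pentagonator, the 2-unitors, the hexagonators and the syllepsis of $\nCob$
  each carry one composite of cells of $Z$ to another. The same 2-morphisms do this
  for $Z'$. So the pentagon, triangle, hexagon and symmetry identities hold in $\cL$.
  Thus $\cL$ is a Picard groupoid, with $\pi_0 = \Omega(Z)$ and $\pi_1 = \CC^\times$.

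  \emph{The sign.} The symmetry of $\xi \otimes \xi$ defines a sign character
  $\varphi$. Replacing $Z$ by $Z^\varphi$ multiplies this symmetry by $\varphi(\xi)$,
  and so makes it the identity. We make this replacement. By the fact recalled above,
  there is then a symmetric monoidal functor $\Lambda$ from $\cL$ to complex lines,
  with $\Lambda(c\ell) = c\Lambda(\ell)$ for $c \in \CC^\times$.

  \emph{The equivalence.} On simple objects, define $\sigma_Y : Z(Y) \to Z'(Y)$ by
  \[
    \sigma_Y(a) = \Lambda(Y,a,a') \otimes a'.
  \]
  The morphisms $\langle 1_Y,f,f'\rangle$ make this independent of the choice of $a'$,
  and linear and functorial in $a$. It extends additively to an equivalence of
  categories. For $W : Y \to Y'$ we have
  \begin{align*}
    \Hom(b',\sigma_{Y'}Z(W)a) &= \Lambda(\zeta) \otimes E_{\xi\zeta}(W), \\
    \Hom(b',Z'(W)\sigma_Ya) &= \Lambda(\xi) \otimes E'_{\xi\zeta}(W).
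  \end{align*}
  When these are nonzero, choose $\ell : \xi \to \zeta$ and identify them by
  $\Lambda(\ell)^{-1} \otimes \ell$. This does not depend on $\ell$. It defines an
  isomorphism $\sigma_W : \sigma_{Y'}Z(W) \cong Z'(W)\sigma_Y$, which is natural in
  2-morphisms because $\ell$ is. It respects composition and identities, by the
  definition of composition in $\cL$ and the functoriality of $\Lambda$. So $\sigma$ is
  a pseudonatural equivalence.

  The monoidal structure of $\Lambda$ gives isomorphisms
  $\sigma(a \cdot b) \cong \sigma(a) \cdot \sigma(b)$, and a unit isomorphism. They form
  modifications, since that structure is natural in $\cL$. Now let $W$ be an associator,
  unitor or symmetry of $\nCob$, and use the cells $f,f'$ of the two theories as bases of
  $E(W)$ and $E'(W)$. Then $\sigma_W$ is $\Lambda(\langle W,f,f'\rangle)^{-1}$. So on
  simple objects, the associativity, unit and symmetry axioms for $\sigma$ are exactly
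  those for $\Lambda$. Hence $\sigma$ is a symmetric monoidal equivalence.
\end{proof}

\subsection{Positive Theories}

The manifold $Y \times S^1$ is the trace of $1_Y$ in $\nCob$: it is the composite of
coevaluation, symmetry and evaluation. The trace of the identity of a 2-vector space is
its zeroth Hochschild homology, which has a basis $[a]$ indexed by the simple objects. A
symmetric monoidal 2-functor preserves traces, so the $[a]$, for $a \in Z(Y)$, form a
basis of $Z_0(Y \times S^1)$. Regard $Y \times D^2$ as a cobordism to $\emptyset$, and put
\begin{equation}
  \lambda(a) = Z_0(Y \times D^2)[a] \in \CC.
\end{equation}
These numbers are preserved by equivalences of ETQFTs.

\begin{definition}
  An ETQFT is \textbf{positive} if $\lambda(a) > 0$ for every $Y$ and every simple
  object $a \in Z(Y)$.
\end{definition}

The identification of $[a]$ with a vector of $Z_0(Y \times S^1)$ uses the symmetry cell
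exactly once, at $a$ and its dual object in $Z(\bar Y)$. These are inverse in
$\Omega(Z)$, so they have the same sign. Therefore
\begin{equation}\label{eq:lambda}
  \lambda_{Z^\varphi}(a) = \varphi(a)\,\lambda_Z(a).
\end{equation}

\begin{theorem}\label{thm:main}
  Let $n \geq 2$, and let $Z : \nCob \to \iiV$ be any ETQFT.
  \begin{enumerate}
  \item Every TQFT $\nCobi \to \Vect$ with the same partition function as $Z$ is
    isomorphic to $Z_0$.
  \item An ETQFT has the same partition function as $Z$ if and only if it is equivalent
    to $Z^\varphi$ for some sign character $\varphi$.
  \item If $Z$ is positive, it is the only positive ETQFT with its partition function, up
    to equivalence. Moreover, $Z^\varphi \simeq Z^\psi$ if and only if an autoequivalence
    of $Z$ takes $\varphi$ to $\psi$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Part (1) is Lemma \ref{lem:factor} together with Theorem \ref{thm:tqft}. Part (2)
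  follows from part (1), Proposition \ref{prop:ext}, and the equality
  $(Z^\varphi)_0 = Z_0$.

  Suppose $Z$ is positive. By (\ref{eq:lambda}), $\varphi(a)$ is the sign of
  $\lambda_{Z^\varphi}(a)$. So $Z^\varphi$ is positive only for $\varphi = 1$, and any
  equivalence $Z^\varphi \to Z^\psi$ takes $\varphi$ to $\psi$. Only one axiom for a
  symmetric monoidal transformation involves the symmetry cells. For data which take
  $\varphi$ to $\psi$, the added signs on its two sides cancel. So such data form an
  equivalence $Z^\varphi \to Z^\psi$ exactly when they form an autoequivalence of $Z$.
\end{proof}

\section{The Twisted Dijkgraaf-Witten Model}\label{sec:DW}

\subsection{Uniqueness of $Z_G^\omega$}

Let $G$ be a finite group and $\omega \in Z^n(BG,U(1))$. We take $Z_G^\omega$ in the form
constructed in \cite{MuW,SW}, and use the following description of it.
\begin{itemize}
\item $Z_G^\omega(Y)$ is the category of representations of the groupoid of $G$-bundles
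  on $Y$, twisted by the transgression of $\omega$. A simple object is a pair $(P,\rho)$,
  with $\rho$ an irreducible projective representation of $\Aut(P)$.
\item A 1-morphism $W$ acts by pulling back to the groupoid of bundles on $W$ and pushing
  forward. The transgression to $W$ identifies the two twistings.
\item A closed $(n-1)$-manifold is sent to the invariant sections of the transgressed line
  bundle. A cobordism acts on these by integration over homotopy fibers with respect to
  groupoid cardinality. On closed $n$-manifolds this gives (\ref{eq:DW}).
\end{itemize}
For $n = 3$ this is the theory described in \cite{morton}, with one adjustment. There the
two twistings over $W$ are required to be equal, whereas in general Stokes' theorem makes
them only cohomologous.

\begin{theorem}\label{thm:DW}
  Let $n \geq 2$. Up to equivalence, the ETQFTs with partition function (\ref{eq:DW}) are
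  classified by the orbits of the autoequivalences of $Z_G^\omega$ on its sign characters.
  Exactly one of them is positive, namely $Z_G^\omega$. In addition:
  \begin{enumerate}
  \item Pairs $(G,\omega)$ and $(G',\omega')$ have the same DW invariants on all closed
    $n$-manifolds if and only if $Z_G^\omega \simeq Z_{G'}^{\omega'}$.
  \item If $n \notin \{3,4,5,8,9\}$, there are at least two inequivalent ETQFTs with
    partition function (\ref{eq:DW}).
  \item If $n \in \{3,4,5,8,9\}$ and $|G|$ is odd, $Z_G^\omega$ is the only one.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Write $Z = Z_G^\omega$. A bundle on $Y \times S^1$ is a bundle $P$ on $Y$ with an
  automorphism $h$. The vector $[(P,\rho)]$ is the section given by the twisted character
  $h \mapsto \tr\rho(h)$ (see \cite{willerton}). The cobordism $Y \times D^2$ integrates
  this section over the pairs with $h = 1$. So
  \[
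    \lambda(P,\rho) = \frac{\dim\rho}{|\Aut(P)|} > 0.
  \]
  Thus $Z$ is positive, and Theorem \ref{thm:main} gives the classification and (1).

  For the rest, recall that the oriented cobordism group $\Omega_k$ is finitely generated,
  has no odd torsion, and vanishes exactly for $k = 1,2,3,6,7$ \cite{wall,MSt}. Every
  $Z(Y)$ is nonzero, so forgetting the simple object gives a surjection
  $\Omega(Z) \to \Omega_{n-2}$. In case (2), the target surjects onto $\{\pm 1\}$. This
  gives a nontrivial sign character, and hence a second theory.

  In case (3), we must show that every sign character $\varphi$ is trivial. First consider
  objects of $Z(S^{n-2})$ supported on the trivial bundle. The twisting is trivial there, so
  these are ordinary representations of $G$. The disk $\emptyset \to S^{n-2}$ gives the
  trivial representation. The sphere $S^{n-1}$ with $k+1$ disks removed, $k$ of its boundary
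  components being incoming, gives the $k$-fold tensor product. If $\rho$ is irreducible,
  then $k = |G|\dim\rho$ is odd, since $\dim\rho$ divides $|G|$. Also $\rho^{\otimes k}$
  contains $(\det\rho)^{\otimes |G|}$, which is trivial. So $\varphi(\rho)^k = 1$, and
  $\varphi(\rho) = 1$.

  Now let $a = (P,\rho)$ be any simple object of $Z(Y)$. In the Atiyah-Hirzebruch spectral
  sequence for $\Omega_{n-2}(BG)$, the term $\Omega_{n-2}$ vanishes, and the other terms are
  finite and killed by $|G|$. So for some odd $m$, the union of $m$ copies of $(Y,P)$ bounds
  a manifold with a bundle $Q$. Since $n - 1 \geq 2$, connected sums make this manifold
  connected. Remove a disk from it to get a cobordism $W$ from $m$ copies of $Y$ to
  $S^{n-2}$.

  The value of $Z(W)(a^{\cdot m})$ at the trivial bundle is a space of sections over the
  groupoid of bundles on $W$ trivialized along $S^{n-2}$. This groupoid has no nontrivial
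  automorphisms, because $W$ is connected. So the space is a direct sum over its isomorphism
  classes, and $Q$ contributes a nonzero summand. Thus $a^{\cdot m}$ is cobordant to an object
  of the kind just treated. Hence $\varphi(a)^m = 1$, and $\varphi(a) = 1$.
\end{proof}

\subsection{Example Calculations in Dimension 3}

Here, and only here, we use the classification of 3-dimensional ETQFTs by Bartlett, Douglas,
Schommer-Pries and Vicary \cite[Theorem 2]{BDSV}, in the form proved by Lim \cite{lim}. It
says that $Z \mapsto Z(S^1)$ is a bijection, on equivalence classes, from ETQFTs to finite
direct sums of modular categories with trivial anomaly. The partition function of the theory
$Z_{\cC}$ of such a modular category $\cC$ is its Reshetikhin-Turaev invariant, normalized by
the common value of the two Gauss sums.

Every surface is built from disks, pairs of pants and their adjoints. So a sign character of
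$Z_{\cC}$ is the same as a $\ZZ/2$-grading $\varphi$ of the tensor category $\cC$. The braiding
of $Z(S^1)$ uses the symmetry cell once, while the tensor product, associator and twist do not
use it. So $Z_{\cC}^\varphi$ corresponds to the ribbon category $\cC^\varphi$ obtained by
multiplying the braiding of two odd objects by $-1$ and keeping the twist. The formula for the
dimension of a simple object $a$ uses the braiding of $a$ with its dual once. So this dimension
is multiplied by $\varphi(a)$.

\begin{corollary}\label{cor:MTC}
  Let $\cC$ and $\cC'$ be modular categories with trivial anomaly. They have the same
  Reshetikhin-Turaev invariants on all closed 3-manifolds if and only if $\cC'$ is ribbon
  equivalent to $\cC^\varphi$ for some $\ZZ/2$-grading $\varphi$. If both have positive
  dimensions, this holds if and only if they are ribbon equivalent.

  Two spherical fusion categories with positive dimensions, for instance two unitary ones, have
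  the same Turaev-Viro invariants on all closed 3-manifolds if and only if they are Morita
  equivalent.
\end{corollary}
\begin{proof}
  The first statement is Theorem \ref{thm:main}(2). If $\cC$ has positive dimensions, then
  $\cC^\varphi$ has them only for $\varphi = 1$, which gives the second.

  The Drinfeld center of a spherical fusion category is modular with trivial anomaly, and its
  Reshetikhin-Turaev invariant is the Turaev-Viro invariant \cite{TVi}. The centers in question
  have positive dimensions. Two pivotal structures differ by a root of unity on each simple
  object, so a braided equivalence between these centers is automatically ribbon. Finally, fusion
  categories are Morita equivalent if and only if their centers are braided equivalent
  \cite[Theorem 3.1]{ENO2}.
\end{proof}

In particular, closed 3-manifolds distinguish any two DW models whose modular categories are
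inequivalent. This includes all the examples of \cite{MS,LT}.

\begin{example}
  Take $G = \ZZ/2$ and $\omega = 1$. Then $Z_G^\omega(S^1)$ has four invertible simple objects
  $1,e,m,em$, with twists $1,1,1,-1$, and there are four sign characters. A ribbon
  autoequivalence must fix $1$ and $em$, and there is one which exchanges $e$ and $m$. So exactly
  three ETQFTs reproduce the untwisted DW invariants of $\ZZ/2$. Their simple objects have
  dimensions $(1,1,1,1)$, $(1,-1,-1,1)$ and $(1,-1,1,-1)$. This shows that part (3) of Theorem
  \ref{thm:DW} fails without a hypothesis on $G$.
\end{example}

\section{Conclusion}

For oriented theories valued in $\iiV$, we have found exactly what is lost by restricting to
closed manifolds. Nothing is lost in codimension 1, and in codimension 2 only the signs of the
traces $\lambda(a)$ can be lost. For the DW model, this means that the choices made in a
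quantization procedure such as Morton's cannot affect the resulting ETQFT, as long as it has the
right partition function and is positive.

We have not treated anomalous theories, other tangential structures, or theories extended below
codimension 2. In particular, Corollary \ref{cor:MTC} makes no claim about modular categories
with nontrivial anomaly.

\end{document}
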